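\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\bA}{\mathbf A}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Renormalization with arbitrary exponents]{Renormalization for unimodal maps with arbitrary exponents and typical combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global hyperbolicity of unimodal renormalization for every real critical exponent $\alpha>1$ and a set of combinatorial types of asymptotic density one. The periods need not be bounded. Among the stationary types of period $p$, the possible exceptions form an exponentially small fraction.
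\end{abstract}

\maketitle

\section{Preliminaries and statements of results}

The Hyperbolicity of Renormalization conjecture describes the infinitely renormalizable unimodal maps with a given critical exponent $\alpha>1$: under renormalization, they should converge to a hyperbolic horseshoe with one unstable direction. For even integers $\alpha$ this is known from the work of Sullivan \cite{Su}, McMullen \cite{McM}, Lyubich \cite{L}, and Avila and Lyubich \cite{AL}. Their methods need a holomorphic extension across the critical point, which does not exist for other exponents.

For general $\alpha$, Martens \cite{Ma} constructed periodic points of renormalization of all types (see also Epstein \cite{E}), without uniqueness or hyperbolicity. Cruz and Smania \cite{CS} studied exponents close to even integers. Gorbovickis and Yampolsky \cite{GY} proved the conjecture for a finite set $\Theta$ of combinatorial types when $\alpha$ lies in a small interval, depending on $\Theta$, around an even integer.

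In this paper the interval of exponents is an arbitrary compact subinterval of $(1,\infty)$, and $\Theta$ may be infinite. In exchange, we impose a combinatorial condition on the elements of $\Theta$. It holds for almost all types, and every finite sequence of types can be continued so that it holds. The case of even exponents is not used in the proof.

The idea that a long renormalization produces an almost pure power map goes back to Eckmann, Epstein and Wittwer \cite{EEW}, who treated one sequence of types for $\alpha=2$. Our condition is a finite version of the slow recurrence of Benedicks and Carleson \cite{BC}, in the topological form studied by Sands \cite{Sa} and by Nowicki and Przytycki \cite{NP}. The transversality we need is derived from Smania's recent work \cite{Sm} on the family $|x|^\alpha+c$.

The main results are Theorem~\ref{main}, which gives the horseshoe, and Theorem~\ref{count}, which shows how large its set of symbols is.

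\subsection{Unimodal maps and their combinatorics}

We consider maps of $[-1,1]$ of the form
$$
f(x)=\psi(-|x|^\alpha),
$$
where $\psi$ is real-analytic with $\psi'>0$ on $[-1,0]$, $\psi(-1)=-1$ and $\psi(0)\le1$. We write $x_k=f^k(0)$. As in \cite{GY}, $\bA^\alpha_r$ is the Banach manifold of such maps for which $\psi(0)<1$ and $\psi$ is holomorphic in the complex $r$-neighborhood of $[-1,0]$ and continuous on its closure. The sup-norm of $\psi$ on this neighborhood defines the metric $\dist_r$. We put $\bA^\alpha=\bigcup_{r>0}\bA_r^\alpha$.

A \emph{type} $\theta$ of period $p=p(\theta)\ge2$ is the order on the line of the points $x_0,\dots,x_{p-1}$ of a critical orbit of least period $p$. It is determined by its \emph{word} $K_1\dots K_{p-1}$, where $K_i\in\{+,-\}$ is the sign of $x_i$. We set $K_{i+p}=K_i$ and leave $K_i$ undefined when $p$ divides $i$. The number of types of period $p$ is asymptotic to $2^{p-1}/p$, see \cite{WR}.

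\begin{definition}
A map $f$ is \emph{$\theta$-renormalizable} if $f^p$ has a fixed point $\beta\ne0$ such that $J=[-|\beta|,|\beta|]$ satisfies $f^p(J)\subset J$, and the intervals $J,f(J),\dots,f^{p-1}(J)$ have disjoint interiors and are ordered according to $\theta$. For the largest such $J$ we set
$$
\cR_\theta f(x)=-f^p(\beta x)/\beta .
$$
\end{definition}

Every type factors uniquely as a product $\theta=\theta_1*\dots*\theta_l$ of \emph{prime} types, and $\cR_\theta=\cR_{\theta_l}\circ\dots\circ\cR_{\theta_1}$, see \cite{Ma}. The prime types are the unimodal permutations of \cite{GY}. Only $O(p2^{p/2})$ types of period $p$ are not prime.

A set $\Theta$ of types is \emph{prefix-free} if the factorization of one element is never an initial segment of the factorization of another. A map is then $\theta$-renormalizable for at most one $\theta\in\Theta$, and we write $\cR_\Theta f=\cR_\theta f$. Every set of prime types is prefix-free, and for such a set $\cR_\Theta$ is the usual renormalization operator. The \emph{combinatorics} of an orbit of $\cR_\Theta$ is the sequence of the types used along it.

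For $1\le j<p$, the \emph{overlap} $R(j)$ is the largest $r\in[0,p-1]$ such that
$$
K_{j+i}=K_i\qquad\text{for all }1\le i\le r\text{ with }j+i\ne p .
$$
A time $j\le p$ is \emph{$N$-free} if $R(i)\le N$ for all $1\le i<j$ with $i+R(i)+1\ge j$.

\begin{definition}\label{regular}
A type of period $p$ is \emph{$(N,\eps,M)$-regular} if $p\ge M/\eps$ and for every $k\in[M,p]$,
\begin{enumerate}[(a)]
\item $R(j)\le\eps k$ for all $j\le\min(k,p-1)$;
\item at least $k/N$ of the times $1,\dots,k$ are $N$-free.
\end{enumerate}
\end{definition}

\subsection{Hyperbolic renormalization attractor}

\begin{theorem}[{\bf Hyperbolic attractor for all exponents}]\label{main}
For every compact set $A\subset(1,\infty)$ and every integer $N\ge2$, there exist $\eps\in(0,1/10)$, $c>0$ and $M_0$ with the following property. Let $M\ge M_0$ be an integer, and let $\Theta$ be a non-empty prefix-free set, finite or infinite, of $(N,\eps,M)$-regular types. Then for every $\alpha\in A$ there is an open set $\cO\subset\bA_1^\alpha$ such that $\cR_\Theta\colon\cO\to\bA_1^\alpha$ is defined and analytic, and the following hold.
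\begin{enumerate}[(i)]
\item (horseshoe property): Every sequence in $\Theta^\bbZ$ is the combinatorics of exactly one two-sided orbit of $\cR_\Theta$ in $\cO$. This correspondence is a topological conjugacy between the shift on $\Theta^\bbZ$ and the action of $\cR_\Theta$ on such orbits. We denote the union of these orbits by $\mathcal I_\Theta^\alpha$.

\item (global stable sets): Let $f\in\bA^\alpha$ and $g\in\mathcal I^\alpha_\Theta$ have the same infinite forward combinatorics $\theta_0,\theta_1,\ldots\in\Theta$. Then for all large $n$ we have $\cR_\Theta^nf\in\cO$ and
$$
\dist_1(\cR_\Theta^nf,\cR_\Theta^ng)\le e^{-c(p(\theta_0)+\dots+p(\theta_{n-1}))}.
$$

\item (hyperbolicity): Along the two-sided orbits in $\cO$ there is an invariant splitting $E^s\oplus E^u$ with uniformly bounded projections and $\dim E^u=1$. In a norm uniformly equivalent to the sup-norm, $D\cR_\theta$ contracts $E^s$ and expands $E^u$ by a factor of at least $e^{cp(\theta)}$.
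\end{enumerate}
\end{theorem}

Let $\omega_n$ denote the prime type of period $n$ with the word $+-\dots-$. The order of the points of any periodic orbit of a unimodal map also defines a type, with $x_1$ taken to be the largest point.

\begin{theorem}[{\bf Abundance of regular types}]\label{count}
\leavevmode
\begin{enumerate}[(i)]
\item Let $N$ be sufficiently large. For every $\eps\in(0,1/10)$ and every $M$, the fraction of types of period $p$ that are not $(N,\eps,M)$-regular is $O(p^{-c})$ for some $c>0$.
\item Let $g$ be a unimodal map of topological entropy $h>0$, and let $N$ be sufficiently large in terms of $g$. For every $\eps\in(0,1/10)$ there is $c>0$ such that, for large $p$, at most $e^{(h-c)p}$ types of orbits of $g$ of period $p$ are not $(N,\eps,\lfloor\eps p\rfloor)$-regular.
\item If $\theta$ has period $q$ and $n\ge3$, then all overlaps of $\theta*\omega_n$ are smaller than $2q$.
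\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $A\subset(1,\infty)$ be compact. The conclusions of Theorem~\ref{main} hold for all $\alpha\in A$ and each of the following sets $\Theta$.
\begin{enumerate}[(i)]
\item A set of prime types that contains, for every $p$, all but a fraction $O(p^{-c})$ of the prime types of period $p$.
\item For every large $p$, a set that contains all but $(2-c)^p$ of the types of period $p$. For each $\theta$ in this set, $\cR_\theta$ has a unique fixed point in $\bA^\alpha$. It is hyperbolic and attracts every map with combinatorics $\theta,\theta,\dots$.
\item Given any finite set $\Theta_0$ of types, the set of all products $\theta*\omega_n$ with $\theta\in\Theta_0$ and $n\ge n_0(A,\Theta_0)$. In particular, every finite sequence of prime types occurs along a hyperbolic periodic orbit of renormalization.
\end{enumerate}
\end{corollary}
\begin{proof}
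For (i) and (ii), take $N$ from Theorem~\ref{count}, with $g(x)=1-2x^2$, and then $\eps$ from Theorem~\ref{main}. For (iii), let $N$ be twice the largest period in $\Theta_0$. Then all times are $N$-free, and the products are regular once $M\ge N/\eps$ and $n\ge M/\eps$. They form a prefix-free set because $n>N$.
\end{proof}

\begin{remark}
We do not prove the full conjecture, which asserts hyperbolicity for all $\alpha>1$ and all types. For instance, Theorem~\ref{main} says nothing about stationary period doubling, so it complements the theorem of \cite{GY} and does not contain it. Its constants are not explicit. Also, the conjugacy in (i) concerns two-sided orbits: we do not prove that $\cR_\Theta$ is injective on $\mathcal I_\Theta^\alpha$.
\end{remark}

We use two known theorems. The first collects the real a priori bounds \cite[Chapter~VI]{MS}, \cite{SV} and the eventual negativity of the Schwarzian derivative \cite{Ko,SV}. Its last two inequalities also follow from the complex bounds in \cite[\S2.2]{GY}, by the Koebe theorem and the Schwarz lemma.

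\begin{theorem}[{\bf Real bounds}]\label{real}
For every compact $A\subset(1,\infty)$ there is $B>0$ such that all sufficiently deep renormalizations $f=\psi(-|x|^\alpha)$ of any infinitely renormalizable map in $\bA^\alpha$, $\alpha\in A$, satisfy
\begin{equation}\label{class}
Sf(x)<0\ \text{ for }x\ne0,\qquad |\psi''/\psi'|\le B,\qquad f'(-1)\ge1+1/B .
\end{equation}
\end{theorem}

The second concerns the \emph{pure} maps $F_t(x)=2t-1-2t|x|^\alpha$, $t\in[1/2,1]$. It is \cite[Theorems 1.3 and 1.4, formula (1.8)]{Sm}, after the change of variable $x\mapsto-(2t)^{1/(\alpha-1)}x$.

\begin{theorem}[{\bf Smania}]\label{smania}
Let $\alpha>1$ and $\eta=\frac12\min(1/\alpha,1-1/\alpha)$.
\begin{enumerate}[(i)]
\item If $0$ has least period $n$ under $F_t$, then $\partial_tx_n/DF_t^{n-1}(x_1)>0$.
\item Suppose that $t<1$, $x_2<0$, and all periodic orbits of $F_t$ are repelling. Let $0<y<x_1$ satisfy $F_t^{d-1}(y)=0$ and $F_t^i(y)<y$ for $0<i<d$. Then
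$$
\sum_{j=0}^{d-1}\frac1{DF_t^j(y)}\ge2^{-1-\alpha/(\alpha-1)}(x_1-y)^{1-\eta}.
$$
\end{enumerate}
\end{theorem}

\begin{remark}\label{interval}
The set of $t$ for which $x_1,\dots,x_{n-1}$ have prescribed non-zero signs is an interval, and $x_n$ vanishes at most once on it. This follows from (i) by induction, since $\partial_tx_n$ has the same sign at all zeros of $x_n$ in such an interval.
\end{remark}

\section{Proof of Theorem~\ref{main}}

Fix $A$ and $N$. In this section $C$ and $c$ denote positive constants that depend only on $A$ and $N$ and may change from line to line. Numbered constants keep their values. We take $\eps$ small in terms of all these constants, and then $M$ large. Thus, for $k\ge M$, constants and powers of $k$ can be absorbed into $e^{C\eps k}$. The type $\theta$ is always $(N,\eps,M)$-regular of period $p$, so $M\le\eps p$.

We use the coordinates $f=(t,\phi)$ defined by
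$$
\psi=-1+2t\phi,\qquad\phi(-1)=0,\quad\phi(0)=1 .
$$
The pure maps correspond to $\phi_0(y)=1+y$, and renormalizable maps have $1/2<t<1$. Let $\|\cdot\|$ be the sup-norm on the $1$-neighborhood of $[-1,0]$. Write $\cR_\theta(t,\phi)=(\hat t,\hat\phi)$ and put
\begin{gather*}
U=\{\phi:\|\phi-\phi_0\|<e^{-C_2M}\},\\
W_\theta=\{f\in[1/2,1]\times U: f\text{ is $\theta$-renormalizable and }\hat t\ge1/2\},
\end{gather*}
where $C_2$ is chosen in Lemma~\ref{trans}. The theorem will follow from two lemmas.

\begin{lemma}[Local structure]\label{local}
The operator $\cR_\theta$ extends analytically to a neighborhood of each point of $W_\theta$. The map $(t,\phi)\mapsto(\hat t,\phi)$ is a diffeomorphism of $W_\theta$ onto $[1/2,1]\times U$. On $W_\theta$ we have $\|\hat\phi-\phi_0\|\le e^{-cp}$, and the image $(\delta\hat t,\delta\hat\phi)$ of any tangent vector $(\delta t,\delta\phi)$ satisfies
\begin{equation}\label{cross}
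|\delta t|\le e^{C_3M}\|\delta\phi\|+e^{-cp}|\delta\hat t|,\qquad
\|\delta\hat\phi\|\le e^{-cp}\big(\|\delta\phi\|+|\delta\hat t|\big).
\end{equation}
\end{lemma}

\begin{lemma}[Global attraction]\label{global}
If $f\in\bA^\alpha$ has infinite forward combinatorics $\theta_0,\theta_1,\ldots\in\Theta$, then $\cR_\Theta^nf\in W_{\theta_n}$ for all large $n$.
\end{lemma}

\subsection{Estimates along the critical orbit}

Let $\cS$ be the class of maps with $\alpha\in A$ and $t\in[1/2,1]$ that satisfy \eqref{class}. After increasing $B$, it contains every map with $t\in[1/2,1]$ and $\|\phi-\phi_0\|\le c$.

Extend $f\in\cS$ to an even map on $I'=(-1-\tau',1+\tau')$, using to the left of $-1$ the M\"obius map with the same $2$-jet at $-1$. For a small constant $\tau'$, the endpoints of $I'$ are mapped to $-1-\tau$, where $\tau'+c\le\tau\le1$. Fix a constant $\Lambda>1$ such that $|f'|\le\Lambda$ and $|f(x)-f(0)|\le\Lambda|x|^\alpha$ on $I'$.

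Suppose that an iterate of $f$ maps an interval $T$ diffeomorphically onto $H$, with inverse $h$. The iterate is $C^2$ and has piecewise non-positive Schwarzian derivative, so $|h'|^{-1/2}$ is concave. This gives the Koebe inequality
\begin{equation}\label{koebe}
|h'(u)|\le\Big(1+\frac{|u-u'|}{\dist(u,\partial H)}\Big)^2|h'(u')|,\qquad u,u'\in H .
\end{equation}
Integrating in $u'$, for either component $T'$ of $T\setminus\{h(u)\}$ we get
\begin{equation}\label{koebe2}
|h'(u)|\le2|T'|/\dist(u,\partial H).
\end{equation}

We say that $f$ \emph{follows $\theta$ up to time $n$} if $x_i$ has sign $K_i$ for all $1\le i\le n$ not divisible by $p$. A $\theta$-renormalizable map follows $\theta$ forever. Put $T_1=(-1-\tau,1+\tau)$. For $j\ge2$, let $T_j$ be the largest open interval around $x_1$ on which $f^{j-1}$ is defined and has no critical point. Set
$$
H_j=f^{j-1}(T_j),\qquad m_j=1/Df^{j-1}(x_1).
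$$

\begin{lemma}\label{orbit}
Let $M\le k\le p$, and let $f\in\cS$ follow $\theta$ up to time $2k$. Then
\begin{enumerate}[(i)]
\item $|x_j|\ge e^{-C\eps k}$ for $1\le j\le\min(k,p-1)$;
\item $\dist(x_j,\partial H_j)\ge e^{-C\eps k}$ and $|Df^{j-i}(x_i)|\ge e^{-C\eps k}$ for $1\le i\le j\le k$;
\item $|T_k|\le e^{-ck}$ and $|m_k|\le e^{-ck}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le i\le\min(k,p-1)$ and $r=R(i)\le\eps k$, the points $x_{i+r+1}$ and $x_{r+1}$ have opposite signs. Hence
\begin{equation}\label{split}
|x_{i+r+1}-x_{r+1}|\ge|x_{r+1}|.
\end{equation}

(i) Choose $i$ in this range with the smallest $|x_i|$. By \eqref{split}, $|x_i|\le|x_{r+1}|\le\Lambda^{r+1}|x_i|^\alpha$. Since $\alpha>1$, the bound follows.

(ii) The interval $H_{j+1}$ is the image of the component of $(H_j\cap I')\setminus\{0\}$ that contains $x_j$. By induction, each endpoint of $H_j$ is either $\pm(1+\tau)$ or a point
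\begin{equation}\label{end}
x_a,\qquad\text{where }1\le a<j\text{ and }R(j-a)\ge a-1 .
\end{equation}
In the second case put $i=j-a$ and $r=R(i)$. The iterate $f^{r+1-a}$ sends $x_j$ and $x_a$ to the two points in \eqref{split}. So $|x_j-x_a|\ge\Lambda^{-r}|x_{r+1}|$, and (i) gives the first bound. The second follows from \eqref{koebe2}, applied to $f^{j-i}\colon f^{i-1}(T_j)\to H_j$.

(iii) We first show that $\xi=\min_{1\le l\le N+1}|x_l|\ge c$. Let $|x_l|=\xi$, and suppose that $\Lambda^{N+1}(2\xi)^\alpha\le\xi/2$. By induction on $n$, we have $|x_{nl+i}-x_i|\le\xi/2$ for all $n\ge1$ and $1\le i\le l$. The signs along the critical orbit are then $l$-periodic. This contradicts $R(l)\le\eps M$.

Now let $j\le k-N-1$ be $N$-free. For an endpoint \eqref{end} of $H_j$ we have $r=R(j-a)\le N$. The iterate $f^{r+1-a}$ sends $x_a$ and the whole interval $f^{j-1}(T_{j+N+1})$ to opposite sides of $0$. So the distance between them is at least $\Lambda^{-N}\xi$. The same interval lies in $I'$, so its distance from $\pm(1+\tau)$ is at least $c$. By \eqref{koebe}, it follows that $|T_{j+N+1}|\le(1-c)|T_j|$.

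Condition (b) provides at least $ck$ such times $j$, at mutual distances at least $N+1$. Hence $|T_k|\le e^{-ck}$. Finally, \eqref{koebe2} and (ii) give $|m_k|\le e^{C\eps k-ck}$, and $\eps$ is small.
\end{proof}

\subsection{Transversality}

Since $\partial_tf=(f+1)/t$, we have
\begin{equation}\label{dt}
m_n\,\partial_tx_n=Q_n/t,\qquad\text{where }Q_n=\sum_{j=1}^n(x_j+1)m_j .
\end{equation}

\begin{lemma}\label{trans}
There are constants $C_0$ and $C_2$ such that $W_\theta$ is non-empty and $Q_p\ge\frac14e^{-C_0M}$ on $W_\theta$.
\end{lemma}

\begin{proof}
The pure maps form a full family \cite[\S II.4]{MS}. Choose $F=F_{t_*}$ with combinatorics $\theta,\theta,\dots$. Then $F\in W_\theta$. It has $t_*<1$ and $x_2<0$, and its periodic orbits are repelling by Singer's theorem.

\emph{Step 1: a partial sum for $F$.} Let $y$ be the left endpoint of $T_M$ and put $s=x_1-y$. By Lemma~\ref{orbit} and $|F'|\le\Lambda$, there is $C_0$ with
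$$
e^{-C_0M}\le s\le e^{-cM}.
$$
Put $n_1=L_1M$, where the constant integer $L_1$ is so large that the bounds of Lemma~\ref{orbit}(iii) satisfy
\begin{equation}\label{tail}
2\sum_{k>n_1}e^{-ck}\le\tfrac14e^{-C_0M}.
\end{equation}
For small $\eps$ we have $n_1<p$.

Write $y_j=F^{j-1}(y)$, and let $d<M$ be the first index with $y_d=0$. Then $[y,x_1]\subset T_d$. For $0<i<d$, the point $F^i(y)\le x_1$ is critical for $F^{d-1}$, so it lies outside $T_d$. Thus $F^i(y)<y$. Also $y>0$, since $x_1\ge c$. Theorem~\ref{smania}(ii) gives
\begin{equation}\label{lower}
\sum_{j=1}^d\frac1{DF^{j-1}(y)}\ge cs^{1-\eta}.
\end{equation}

We claim that for $j\le d$, the interval between $y_j$ and $x_j$ is at distance at least $\rho=e^{-C\eps M}$ from $\partial H_j$. By Lemma~\ref{orbit}(ii), it is enough to compare $y_j$ with an endpoint \eqref{end}. Put $i=j-a$ and $r=\min(R(i),d-i-1)\ge a-1$. The point $y_{i+r+1}$ either vanishes or has the sign opposite to that of $x_{r+1}$. Therefore $|y_j-x_a|\ge\Lambda^{-r}|x_{r+1}|$, which proves the claim.

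Let $w=|x_j-y_j|\le2$. On the interval between $y_j$ and $x_j$, the inverse of $F^{j-1}$ has mean absolute derivative $s/w$. By \eqref{koebe},
$$
\Big|\frac1{DF^{j-1}(y)}-m_j\Big|\le\frac sw\Big(\Big(1+\frac w\rho\Big)^2-1\Big)\le\frac{4s}{\rho^2},\qquad j\le d .
$$
For $d<j\le n_1$, the left component of $T_j\setminus\{x_1\}$ has length at most $s$, so $|m_j|\le e^{C\eps n_1}s$ by \eqref{koebe2}. Hence $\sum_{j\le n_1}m_j$ differs from the sum in \eqref{lower} by at most $e^{C\eps n_1}s$.

A pure map satisfies $\alpha(x_{j+1}-x_1)m_{j+1}=x_jm_j$. Summing over $j<n$ gives
$$
Q_n=\Big(1+\frac{\alpha x_1}{\alpha-1}\Big)\sum_{j=1}^nm_j-\frac{x_nm_n}{\alpha-1}.
$$
Since $s\le e^{-cM}$ and $\eps$ is small, we conclude that
$$
Q_{n_1}(F)\ge cs^{1-\eta}-e^{C\eps n_1}s\ge s\ge e^{-C_0M}.
$$

\emph{Step 2: a box around $F$.} Consider the box $|t-t_*|\le e^{-C_1M}$, $\|\phi-\phi_0\|\le e^{-C_1M}$. In it, the points $x_1,\dots,x_{n_1}$ move by at most $C\Lambda^{n_1}e^{-C_1M}$. For $F$ we have $|x_j|^{-1},|m_j|\le e^{C\eps n_1}$ for $j\le n_1$, and $|F''(x)/F'(x)|\le C/|x|$. So for a large constant $C_1$, we have $Q_{n_1}\ge\frac12e^{-C_0M}$ throughout the box. By \eqref{tail},
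\begin{equation}\label{box}
Q_n\ge\tfrac14e^{-C_0M}
\end{equation}
for every $n\in[n_1,p]$ and every map of $\cS$ in the box that follows $\theta$ up to time $2n$.

\emph{Step 3: $W_\theta$ lies in the box.} Put $n_2=L_2M$, with a constant integer $L_2\ge L_1$ such that $8e^{C_0M-cn_2}<e^{-C_1M}$. Here $c$ is the constant in Lemma~\ref{orbit}(iii). For small $\eps$ we have $2n_2<p$.

Let $(t,\phi)\in W_\theta$. The first $2n_2$ points of the critical orbits of $(t,\phi)$ and $F_t$ differ by at most $C\Lambda^{2n_2}e^{-C_2M}$. By Lemma~\ref{orbit}(i), we can fix $C_2\ge C_1$ so large that $F_t$ follows $\theta$ up to time $2n_2$. By Remark~\ref{interval}, so do all pure maps with parameter between $t_*$ and $t$. As long as they stay in the box, \eqref{dt} and \eqref{box} give $|\partial_tx_{n_2}|\ge\frac14e^{cn_2-C_0M}$. Since $|x_{n_2}|\le1$, the parameter cannot reach the boundary of the box. Thus $(t,\phi)$ lies in the box, and \eqref{box} applies with $n=p$.
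\end{proof}

\subsection{The return map}

In this subsection $E$ stands for any quantity of the form $e^{C\eps p}$. It absorbs both $p$ and $e^{CM}$.

Let $f\in\cS$ be $\theta$-renormalizable, and let $b=|\beta|$. Since $f(J)\subset T_p$, Lemma~\ref{orbit} gives $b\le e^{-cp}$. Hence $Eb\le e^{-cp}$, with a smaller $c$. The interval $f^p(J)$ has length at most $2b$ and contains $x_p$, while $\dist(x_p,\partial H_p)\ge1/E$. So by \eqref{koebe}, the distortion of $f^{p-k}$ on $f^k(J)$ is at most $2$. Consequently, for $0<k<p$,
\begin{equation}\label{cycle}
|f^k(J)|\le Eb,\quad\dist(f^k(J),J)\ge1/E,\quad|Df^{p-k}|\ge1/E\text{ on }f^k(J).
\end{equation}
Put $G=f^{p-1}\circ\psi$. Then $\cR_\theta f(x)=\hat\psi(-|x|^\alpha)$, where $\hat\psi(y)=-G(b^\alpha y)/\beta$. If $\hat t\ge1/2$, bounded distortion gives
\begin{equation}\label{size}
cb\le|G'(y)|\,b^\alpha\le Cb,\qquad y\in[-b^\alpha,0].
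\end{equation}

We extend $G$ to the complex plane by means of an elementary lemma.

\begin{lemma}\label{germs}
Let $g_0,\dots,g_{p-1}$ be holomorphic in $|u|<\sigma$, with $g_k(0)=0$ and $|g_k''/g_k'|\le1/\sigma$. Suppose that $|g_k'(0)\cdots g_{p-1}'(0)|\ge1/E_0$ for every $k$. Put
$$
\kappa=g_0'(0)\cdots g_{p-1}'(0),\qquad\Gamma(u)=g_{p-1}\circ\dots\circ g_0(u/\kappa).
$$
Then $\Gamma$ is holomorphic in $|u|<\sigma/(4pE_0)$, where it satisfies $|\Gamma''/\Gamma'|\le2pE_0/\sigma$.
\end{lemma}

\begin{proof}
Let $h_0(u)=u/\kappa$ and $h_{k+1}=g_k\circ h_k$, so that $|h_k'(0)|\le E_0$. Assume that $|h_k''/h_k'|\le2kE_0/\sigma$ on the disk. Then $|h_k'|\le e^{1/2}E_0<2E_0$ and $|h_k|<\sigma$ there. The chain rule gives the same assertion for $k+1$.
\end{proof}

Call $\psi$ \emph{$\sigma$-good} if it is holomorphic and satisfies $|\psi''/\psi'|\le1/\sigma$ in the $\sigma$-neighborhood of $[-1,0]$.

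\begin{lemma}\label{improve}
Let $f\in\cS$ be $\theta$-renormalizable with $\hat t\ge1/2$. If $\psi$ is $\sigma$-good with $\sigma\le1/2$, then $\hat\psi$ is $e^{cp}\sigma$-good. If $\sigma=1/2$, then $\|\hat\phi-\phi_0\|\le e^{-cp}$.
\end{lemma}

\begin{proof}
Fix $y\in[-b^\alpha,0]$. For $0<k<p$, let $z_k=f^{k-1}(\psi(y))\in f^k(J)$, and set
\begin{equation}\label{gk}
g_0(u)=\psi(y+u)-\psi(y),\qquad g_k(u)=f(z_k+u)-f(z_k).
\end{equation}
Near $z_k$ we use the branch $f(z)=\psi(-(\pm z)^\alpha)$ with the sign of $z_k$. By \eqref{cycle}, Lemma~\ref{germs} applies with $\sigma/E$ in place of $\sigma$ and with $E_0=E$. Together with \eqref{size}, it shows that $\hat\psi$ is $\sigma/(Eb)$-good. The last assertion follows by integrating $\hat\psi''/\hat\psi'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{global}]
By Theorem~\ref{real}, all deep renormalizations of $f$ lie in $\cS$. Each of them has a $\sigma$-good $\psi$ for some $\sigma>0$. By Lemma~\ref{improve}, from some moment on we may take $\sigma=1/2$. One step later, $\|\phi-\phi_0\|\le e^{-cM/\eps}<e^{-C_2M}$.
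\end{proof}

\begin{proof}[Proof of Lemma~\ref{local}]
Let $f\in W_\theta$. Its $\psi$ is $\frac12$-good, so the bound on $\hat\phi-\phi_0$ is given by Lemma~\ref{improve}. Let $\kappa$ and $\Gamma$ correspond to \eqref{gk} with $y=0$, and put $w=\kappa b^\alpha$. Then $G(y)=x_p+\Gamma(\kappa y)$, where $\Gamma(u)=u+O(Eu^2)$ for $|u|<1/E$. By \eqref{size}, $cb\le|w|\le Cb$. The definitions give
\begin{equation}\label{formulas}
x_p=(1-2\hat t)\beta,\qquad2\hat t\beta=\Gamma(-w),\qquad\hat\phi(y)=1-\frac{\Gamma(wy)}{\Gamma(-w)} .
\end{equation}

\emph{Analyticity.} We have $\kappa\beta<0$, and the condition $\hat t\ge1/2$ means $\kappa x_p\ge0$. Let $z$ be any fixed point of $f^p$ with $\kappa z<0$ and $|\kappa||z|^\alpha\le e^{-cp}$. Its multiplier is
$$
\alpha(1-x_p/z)\big(1+O(Ee^{-cp})\big)>1 .
$$
Two consecutive fixed points cannot both have multiplier greater than $1$. So $\beta$ is the only such point, and it continues analytically with $f$. The formulas \eqref{formulas} now extend $\cR_\theta$ analytically near $f$.

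By \eqref{cycle}, the intervals $f^k(J)$, $0<k<p$, stay disjoint from $J$ under small perturbations. If $f^p(J)\subset J$, this makes them pairwise disjoint. Hence a nearby map belongs to $W_\theta$ exactly when the continued value of $\hat t$ lies in $[1/2,1]$.

\emph{The estimates.} Consider a tangent vector, and put
$$
\xi=|\delta t|+\|\delta\phi\|,\qquad\zeta=\xi+|\delta x_p| .
$$
Solving $\delta x_{k+1}=f'(x_k)\delta x_k+\delta f(x_k)$ backwards from time $p$, we get
$$
\delta x_k=\frac{\delta x_p}{Df^{p-k}(x_k)}-\sum_{j=k}^{p-1}\frac{\delta f(x_j)}{Df^{j+1-k}(x_k)} .
$$
By Lemma~\ref{orbit}(ii), $|\delta x_k|\le E\zeta$.

Now regard $\kappa$ and $\Gamma$ as functions of the \emph{independent} complex variables $z_1,\dots,z_{p-1},\psi$ in \eqref{gk}. Let each variable move by at most $1/E$, for a sufficiently large $E$. Each $g_k'(0)$ then changes by a factor $e^{O(1/p)}$, so Lemma~\ref{germs} still applies. The Cauchy estimates give
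$$
|\delta\kappa/\kappa|\le E\zeta,\qquad|\delta\Gamma(u)|\le E\zeta|u|^2\quad\text{for }|u|<1/E .
$$

The logarithmic derivative of the second formula in \eqref{formulas} reads
$$
\frac{\delta\hat t}{\hat t}+\frac{\delta b}b=\big(1+O(Eb)\big)\Big(\frac{\delta\kappa}\kappa+\alpha\frac{\delta b}b\Big)+O(Eb\zeta).
$$
Since $\alpha>1$, we obtain $|\delta b/b|+|\delta w/w|\le E(|\delta\hat t|+\zeta)$. The first and third formulas now give $|\delta x_p|+\|\delta\hat\phi\|\le Eb(|\delta\hat t|+\zeta)$. The term $Eb|\delta x_p|$ on the right can be absorbed, so
\begin{equation}\label{small}
|\delta x_p|+\|\delta\hat\phi\|\le e^{-cp}\big(|\delta\hat t|+|\delta t|+\|\delta\phi\|\big).
\end{equation}

On the other hand, solving the same recursion forwards gives
$$
m_p\,\delta x_p=\frac{Q_p}t\,\delta t+2t\sum_{j=1}^pm_j\,\delta\phi(-|x_{j-1}|^\alpha).
$$
By Lemma~\ref{orbit}, $|m_p|\le1$ and $\sum_j|m_j|\le e^M$. By Lemma~\ref{trans}, $Q_p\ge\frac14e^{-C_0M}$. Therefore $|\delta t|\le e^{CM}(\|\delta\phi\|+|\delta x_p|)$. Since $M\le\eps p$, this inequality and \eqref{small} imply \eqref{cross}.

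\emph{Bijectivity.} Taking $\delta\phi=0$ in \eqref{cross} shows that $\partial_t\hat t\ne0$. So the map
$$
\pi\colon W_\theta\to[1/2,1]\times U,\qquad\pi(t,\phi)=(\hat t,\phi),
$$
is a local diffeomorphism, including at the boundary.

It is also proper. Indeed, suppose that $\pi(f_n)$ converges, and pass to a subsequence along which $t$ and $\beta$ converge. By \eqref{size}, $b^{\alpha-1}\ge c\Lambda^{-p}$, so the limit of $\beta$ is non-zero. The relations $f^p(J)\subset J$ and \eqref{cycle} pass to the limit. Hence the limit map lies in $W_\theta$.

Since $W_\theta\ne\emptyset$, the map $\pi$ is a finite covering. Its fiber over $(1/2,\phi_0)$ consists of pure maps with a periodic critical orbit of type $\theta$. By Remark~\ref{interval}, there is at most one such map. Thus $\pi$ is bijective.
\end{proof}

\subsection{The horseshoe and its stable sets}

The rest is the standard cone argument for maps given in cross form.

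\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cO$ be the union over $\theta\in\Theta$ of the disjoint open sets $\{f\in W_\theta:1/2<\hat t<1\}$. By Lemma~\ref{local}, the relation $\cR_\theta(t,\phi)=(\hat t,\hat\phi)$ on $W_\theta$ can be written as
$$
t=\mathcal T_\theta(\hat t,\phi),\qquad\hat\phi=\Phi_\theta(\hat t,\phi),
$$
where $(\hat t,\phi)$ ranges over the convex set $[1/2,1]\times U$. Hence \eqref{cross} holds for differences of points of $W_\theta$ as well as for tangent vectors.

Put $D=e^{C_3M}$ and $\gamma=e^{-cp(\theta)}$, with the constants from \eqref{cross}. For small $\eps$ we have $\gamma D\le1/10$ and $\gamma\le\frac12e^{-C_2M}$. We use the norm $\max(|\delta t|,2D\|\delta\phi\|)$ and the cone $\mathcal C=\{|\delta t|>2D\|\delta\phi\|\}$. Two facts follow directly from \eqref{cross}.
\begin{enumerate}[(1)]
\item If a vector lies in $\mathcal C$, then $|\delta\hat t|\ge|\delta t|/(2\gamma)$ and $\|\delta\hat\phi\|\le2\gamma|\delta\hat t|$. In particular, its image lies in $\mathcal C$.
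\item If the image of a vector is not in $\mathcal C$, then $\|\delta\hat\phi\|\le2\gamma\|\delta\phi\|$.
\end{enumerate}

(i) A two-sided orbit with combinatorics $(\theta_n)$ is a solution of
\begin{equation}\label{system}
t_n=\mathcal T_{\theta_n}(t_{n+1},\phi_n),\qquad\phi_{n+1}=\Phi_{\theta_n}(t_{n+1},\phi_n).
\end{equation}
The right-hand side preserves the complete space of sequences with $t_n\in[1/2,1]$ and $\|\phi_n-\phi_0\|\le\frac12e^{-C_2M}$. By \eqref{cross}, it contracts the supremum of our norm by a factor $3/4$. So there is exactly one solution. It lies in $\cO$, since each of its terms is renormalizable.

If two sequences of types agree for $|n|\le l$, the same contraction shows that the solutions differ at $n=0$ by $O((3/4)^l)$. Thus the orbit depends continuously on its combinatorics. The inverse correspondence is continuous because the type is locally constant on $\cO$.

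(ii) By Lemma~\ref{global}, $\cR_\Theta^nf\in\cO$ for large $n$. The differences between $\cR_\Theta^nf$ and $\cR_\Theta^ng$ are then bounded, so by (1) they never enter $\mathcal C$. By (2), their norm is multiplied by at most $2e^{-cp(\theta_n)}$ at step $n$. This gives (ii) with a smaller $c$.

(iii) Linearize \eqref{system} along a two-sided orbit. By the same contraction, for each $\delta\phi_0$ there is a unique bounded solution on $n\ge0$. The initial vectors of these solutions form a closed hyperplane $E^s$. By (1) it is disjoint from $\mathcal C$, and by (2) it is contracted.

Likewise, for each $\delta t_0$ there is a unique bounded solution on $n\le0$. This defines a line $E^u$. If $\delta t_0\ne0$, all terms of the solution lie in $\mathcal C$, since otherwise (1) and (2) would force unbounded growth in backward time. So $E^u$ is expanded, and it satisfies $2D\|\delta\phi\|\le\frac25|\delta t|$. Hence the projections of $E^s\oplus E^u$ are uniformly bounded. Invariance follows from uniqueness.
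\end{proof}

\section{Proof of Theorem~\ref{count}}

Let $K$ be a word of length $p-1$. An interval of indices $(i,i+l]\subset[1,p-1]$, with $i,l\ge1$, is a \emph{copy} if $K_{i+u}=K_u$ for $1\le u\le l$. Each letter of a copy is determined by an earlier letter. Parts (i) and (ii) rest on the fact that irregular words contain many such letters.

\begin{lemma}\label{copies}
Let $N\ge100$ and $\eps<1/10$, and let $k\le p$ be large. If (a) or (b) of Definition~\ref{regular} fails at $k$, then one of the following holds.
\begin{enumerate}[(A)]
\item There is a copy in $[1,2k]$ of length at least $\eps k/3$.
\item There is a family of at most $2k/N$ disjoint copies in $[1,k)$, of total length at least $k/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $R(j)\ge r=\lfloor\eps k\rfloor+1$ for some $j\le k$. If $p-1-j\ge\eps k/3$, the copy $(j,\min(j+r,p-1)]$ gives (A). Otherwise the overlap extends past time $p$, and the copy $(p-j,r]$ gives (A).

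Suppose that (a) holds at $k$ and (b) fails. More than $k/2$ times are then covered by intervals $(i,i+R(i)+1]$ with $i<k$ and $N<R(i)\le\eps k$. A disjoint subfamily has total length at least $k/4$, and it has at most $2k/N$ members. Remove the last point of each member, and all points that are at least $k$. What remains is a family of copies of total length at least $k/4-2k/N-\eps k-1\ge k/10$.
\end{proof}

There are at most $4k^2$ possible intervals in case (A). For large $k$ there are at most $e^{\nu(N)k}$ possible families in case (B), where $\nu(N)\to0$ as $N\to\infty$.

\begin{proof}[Proof of (i)]
Choose $K\in\{+,-\}^{p-1}$ uniformly at random. For large $p$, it is the word of a type with probability at least $1/(2p)$. Put $n=\lfloor\log_2p-3\log_2\log_2p\rfloor$, and let $Z$ be the word $+-\dots-$ of length $n$.

If the word of a type contains $Z$, then it begins with $Z$. Indeed, $x_1$ is the largest point of the orbit, and $f$ decreases on the right of $0$ and increases on the left. So the types whose words do not begin with $Z$ form a fraction of at most
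$$
2p(1-2^{-n})^{\lfloor(p-1)/n\rfloor}\le2pe^{-c(\log p)^2}.
$$

Now condition on $K$ beginning with $Z$. Then $R(j)=0$ for $j<n$, so regularity can fail only at some $k\ge n$. Every copy starts with $+$, so it lies after position $n$. By Lemma~\ref{copies}, for large $N$ the conditional probability of failure at $k$ is at most
$$
4k^2\,2^{-\eps k/3}+e^{\nu(N)k}\,2^{-k/10}\le e^{-ck}.
$$
These words account for a fraction of at most $2p\,2^{-n}\sum_{k\ge n}e^{-ck}=O\big((\log p)^3e^{-cn}\big)$ of the types.
\end{proof}

\begin{proof}[Proof of (ii)]
The word of the type of a periodic orbit of $g$ is an initial segment of the itinerary of its largest point. By \cite{MSz}, for every $\delta>0$, at most $C_\delta e^{(h+\delta)l}$ words of length $l$ occur in the itineraries of $g$. A word is determined by the positions of a disjoint family of copies and by the pieces between them.

In case (A) there are two pieces, so the number of words is at most
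$$
4k^2C_\delta^2\,e^{(h+\delta)(p-\eps k/3)}.
$$
In case (B), use $h/20$ in place of $\delta$ for the pieces inside $[1,k)$. Their total length is at most $0.9k$, so the number of words is at most
$$
e^{\nu(N)k}\,C_{h/20}^{\,2k/N+1}\,e^{0.945hk}\cdot C_\delta e^{(h+\delta)(p-k)}\le C_\delta\,e^{(h+\delta)p-hk/20}.
$$
This holds for all $N$ that are large in terms of $g$ alone. Sum over $\lfloor\eps p\rfloor\le k\le p$, with $\delta$ much smaller than $h\eps^2$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $Y$ be the word of $\theta$. By the product rule \cite{DGP}, the word of $\theta*\omega_n$ is
$$
Y\,e\,Y\,\bar e\,Y\,\bar e\cdots\bar e\,Y,
$$
where $e$ and $\bar e$ are opposite signs, and $p=nq$. Suppose that $R(j)\ge2q$. Then $K_{j+q}=e$ and $K_{j+2q}=\bar e$, whenever these letters are defined.

If $q$ does not divide $j$, both letters are defined and equal, which is impossible. If $q$ divides $j$, the first condition forces $j+q=p$. Then $K_{j+2q}=K_q=e$, which contradicts the second.
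\end{proof}

\end{document}
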